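\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\fA}{\mathfrak{A}}\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fM}{\mathfrak{M}}\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fU}{\mathfrak{U}}\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\aA}{\mathcal{A}}\newcommand{\dD}{\mathcal{D}}
\newcommand{\eE}{\mathcal{E}}\newcommand{\fF}{\mathcal{F}}
\newcommand{\gG}{\mathcal{G}}\newcommand{\hH}{\mathcal{H}}
\newcommand{\nN}{\mathcal{N}}\newcommand{\oO}{\mathcal{O}}
\newcommand{\pP}{\mathcal{P}}\newcommand{\qQ}{\mathcal{Q}}
\newcommand{\sS}{\mathcal{S}}\newcommand{\uU}{\mathcal{U}}
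\newcommand{\vV}{\mathcal{V}}\newcommand{\wW}{\mathcal{W}}
\newcommand{\xX}{\mathcal{X}}\newcommand{\yY}{\mathcal{Y}}
\newcommand{\zZ}{\mathcal{Z}}
\newcommand{\bD}{\mathbf{D}}\newcommand{\bT}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}^{\ast}}\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\DT}{\mathcal{DT}}\newcommand{\tDT}{\widetilde{\mathcal{DT}}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Sing}{Sing}\DeclareMathOperator{\Filt}{Filt}
\DeclareMathOperator{\Grad}{Grad}\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\QCoh}{QCoh}\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\SSu}{SS}\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Imm}{Im}

\title[Window theorem without good moduli spaces]{Semiorthogonal decompositions for categorical Donaldson-Thomas theory without good moduli spaces}
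\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every $\Theta$-stratification of the $(-1)$-shifted cotangent of a quasi-compact quasi-smooth derived stack gives a semiorthogonal decomposition of its Donaldson-Thomas category, with a window equivalent to the DT category of the semistable locus. Toda proved this for stacks with a good moduli space satisfying a formal neighborhood condition. We need neither hypothesis, nor $\Theta$-reductivity. After completing the DT categories, the result holds for any $\Theta$-stratum in any quasi-compact conical open substack. As an application, we prove Toda's conjectures on fully-faithful wall-crossing functors for Pandharipande-Thomas categories, and from PT to MNOP categories, for every smooth projective surface and every curve class.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

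\section{Introduction}

\subsection{Background}
Let $\fM$ be a quasi-smooth derived stack and let $\nN=t_0(\Omega_{\fM}[-1])$. Toda~\cite{TodDT} attaches to a conical open substack $\uU\subset\nN$ its $\C$-equivariant Donaldson-Thomas (DT) category $\DT(\uU)$. It is the quotient of the bounded derived category $\Coh(\fM)$ by the objects whose singular supports miss $\uU$. To compare these categories under a change of stability, one wants to realize them as subcategories, as the window theorem~\cite{HL15,BFK} does for GIT quotients. There are two basic results of this kind for $\Theta$-stratifications.
\begin{enumerate}
\item Halpern-Leistner~\cite{HLder} treats $\Theta$-stratifications of $\fM$ itself, provided that the dual obstruction spaces have non-negative weights along the centers.
\item Toda~\cite[Theorem~1.1]{TodTheta} treats $\Theta$-stratifications of $\nN$, with no weight condition. He assumes that $t_0(\fM)$ has a good moduli space satisfying the formal neighborhood theorem, and that the stratification comes from a line bundle and a norm on $t_0(\fM)$.
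\end{enumerate}
Later decompositions have similar hypotheses. Those of Bu, P\u{a}durariu and Toda~\cite{BPT} concern quasi-symmetric stacks with good moduli spaces. Those of~\cite{TodLim} concern limit categories of symmetric stacks, and require the weight condition in (1) and good moduli spaces for the centers.

These hypotheses fail in the motivating example of a local surface $X\to S$. A semistable object on $X$ can have an unstable direct image on $S$, so $\fM$ must contain unstable objects, and in general it has no good moduli space. P\u{a}durariu and Toda~\cite[Section~1.2]{PT} name this as the reason why their categorical DT/PT correspondence is confined to reduced curve classes. In this paper we remove the hypotheses in (2).

\subsection{Semiorthogonal decompositions of DT categories}
Our stacks have affine diagonal, a convention which is relaxed in Remark~\ref{rmk:diag}. The center $\zZ$ of a $\Theta$-stratum in an open substack of $\nN$ is open in the $(-1)$-shifted cotangent of $\Grad(\fM)$. Its DT category is the direct sum of its weight parts $\DT(\zZ)_j$, $j\in\mathbb{Z}$.

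\begin{thm}[Corollary~\ref{cor:main}]\label{intro:main}
Let $\fM$ be a quasi-compact quasi-smooth derived stack, and let
\[
\nN=\sS_1\sqcup\cdots\sqcup\sS_N\sqcup\nN^{\rm ss}
\]
be any $\Theta$-stratification, with centers $\zZ_i$. For all $m_1,\ldots,m_N\in\mathbb{R}$ there is a semiorthogonal decomposition
\[
\DT(\nN)=\langle\dD_{1,<m_1},\ldots,\dD_{N,<m_N},\wW_{m_\bullet},\dD_{N,\ge m_N},\ldots,\dD_{1,\ge m_1}\rangle
\]
with the following properties.
\begin{enumerate}
\item The categories $\dD_{i,<m_i}$ and $\dD_{i,\ge m_i}$ decompose semiorthogonally into the categories $\DT(\zZ_i)_j$ with $j<m_i$ and $j\ge m_i$ respectively, in increasing order of $j$.
\item The quotient functor restricts to an equivalence $\wW_{m_\bullet}\to\DT(\nN^{\rm ss})$.
\end{enumerate}
\end{thm}

This follows from a statement in which nothing is assumed about the complement of the open substack. Let $\tDT(\uU)$ be the category of compact objects in the singular support quotient of $\IndCoh(\fM)$. It is the idempotent completion of $\DT(\uU)$ whenever the kernel of that quotient is compactly generated.

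\begin{thm}[Theorem~\ref{thm:sod}]\label{intro:one}
Let $\fM$ be quasi-smooth, $\uU\subset\nN$ any quasi-compact conical open substack, and $\sS\subset\uU$ any $\Theta$-stratum, with center $\zZ$. For each $m\in\mathbb{Z}$ there is a semiorthogonal decomposition
\[
\tDT(\uU)=\langle\ldots,\tDT(\zZ)_{m-1},\wW_m,\tDT(\zZ)_m,\tDT(\zZ)_{m+1},\ldots\rangle
\]
such that $\wW_m\to\tDT(\uU\setminus\sS)$ is an equivalence.
\end{thm}

In this generality the completion is necessary (Example~\ref{exam:nodes}). It changes nothing if the complement of $\uU$ is itself $\Theta$-stratified (Proposition~\ref{prop:acc}).

As in~\cite{TodTheta}, the embeddings are given by $p_*q^*$ for the correspondence
\[
\Grad(\fM)\xleftarrow{\ q\ }\Filt(\fM)\xrightarrow{\ p\ }\fM .
\]
Without a good moduli space, $p$ need not be proper, so $p_*$ need not preserve coherence or be left adjoint to $p^!$. There are also no \'etale local models with reductive groups. We deal with the first problem by a version of Kashiwara's lemma: $p$ behaves like a closed immersion wherever it induces an immersion on singular supports (Proposition~\ref{prop:K}). Its proof uses the relative de Rham prestacks which Arinkin and Gaitsgory~\cite{AG18} employ in their gluing theorem. For the second problem, we show that smooth charts with torus actions suffice for all finiteness statements. Full faithfulness then follows from a weight argument of the kind used in~\cite{HLder}.

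\subsection{Application: wall-crossing for arbitrary curve classes}
Let $S$ be a smooth projective surface, $X=\mathrm{Tot}_S(\omega_S)$ and $(\beta,n)\in\mathrm{NS}(S)\oplus\mathbb{Z}$. Write $P_n^t(X,\beta)$ for the moduli space of $\mu_t^\dag$-semistable D0-D2-D6 bound states with respect to an ample divisor $H$. For $t\gg0$ it is the space $P_n(X,\beta)$ of stable pairs. Write $I_n(X,\beta)$ for the Hilbert scheme of compactly supported curves.

\begin{thm}[Theorem~\ref{thm:wall}]\label{intro:wall}
For all $S,H,\beta,n$ and every wall $t>0$ with adjacent chambers $t_-<t<t_+$, there are fully-faithful functors
\[
\DT(P_n^{t_-}(X,\beta))\hookrightarrow\DT(P_n^{t_+}(X,\beta)),\qquad
\DT(P_n(X,\beta))\hookrightarrow\DT(I_n(X,\beta)).
\]
\end{thm}

This proves~\cite[Conjecture~1.3]{TodTheta} and~\cite[Conjectures~1.3.1, 1.3.2]{TodDT}, for the uncompleted categories in which they are stated. Toda proved them for reduced classes and for the resolved conifold~\cite{TodDT}, and proved the first one at the walls of a $(-1,-1)$-curve for relative reduced classes~\cite[Theorem~1.4]{TodTheta}. For reduced classes, the complement of the second embedding is described in~\cite{PT}. We do not describe the complements here.

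The strategy of including one window in the other is that of~\cite{KT,TodTheta}, where the inclusion comes from the magic window theorem of~\cite{HLS}, built on~\cite{SVdB}. We prove the required inclusion directly, by a convexity argument which uses only tori of rank two.

\subsection{Notation and convention}
Stacks are locally of finite presentation over $\mathbb{C}$. Categories are dg-categories and functors are derived. In a semiorthogonal decomposition there are no morphisms from right to left. We write $\C$ for the group scaling the fibers of $\nN$, and call $\C$-invariant subsets conical. For a complex or virtual representation $W$ of a torus and a cocharacter $\lambda$, we write $\langle\lambda,W\rangle$ for the $\lambda$-weight of $\det W$, and $W^{\lambda<0}$ for the part of negative weight, and so on. Numbered references to~\cite{TodDT} follow the arXiv version.

\section{Singular supports and DT categories: review}

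\subsection{Singular supports}
Write $\Sing\fM=t_0(\Omega_\fM[-1])$, and $\SSu(\fF)$ for the singular support of $\fF$. A morphism $f\colon\fA\to\fB$ of quasi-smooth stacks gives maps
\[
\Sing\fA\xleftarrow{\ f^\diamondsuit\ }t_0(\fA)\times_{t_0(\fB)}\Sing\fB\xrightarrow{\ f^\spadesuit\ }\Sing\fB ,
\]
and $f^\diamondsuit$ is a closed immersion if $f$ is quasi-smooth. For a conical closed subset $C\subset\Sing\fM$, the inclusion of $\IndCoh_C(\fM)$ has a continuous right adjoint $\Gamma_C$. For $\Lambda=C\setminus C'$ with $C'\subset C$ conical and closed, we set
\[
\Gamma_\Lambda=\Cone(\Gamma_{C'}\to\Gamma_C),\qquad
\bD(\Lambda)=\Imm\Gamma_\Lambda=\IndCoh_C(\fM)\cap\IndCoh_{C'}(\fM)^\perp .
\]
We use the following results of~\cite[\S5.4, Proposition~7.1.3, \S7.6, \S8.2]{AG15}.
\begin{itemize}
\item[(S1)] Let $\fU$ be the derived zero locus of a map $s\colon Y\to V$ from a smooth affine scheme to a vector space. The action of $\QCoh(Y)$ on $\IndCoh(\fU)$ extends to $\QCoh([Y\times V^\vee/\C])$, and $\Gamma_\Lambda$ is the action of the local cohomology complex of $\oO$ along $\Lambda$. On any $\fM$, the functor $\Gamma_\Lambda$ commutes with smooth pull-backs and with the action of $\QCoh(\fM)$. Hence it depends only on $\Lambda$, and $\Gamma_\Lambda\Gamma_{\Lambda'}=\Gamma_{\Lambda\cap\Lambda'}$.
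\item[(S2)] Let $\fA,\fB$ be affine, and let $C_1\subset\Sing\fA$, $C_2\subset\Sing\fB$ be conical and closed. If $(f^\spadesuit)^{-1}C_2\subset(f^\diamondsuit)^{-1}C_1$, then $f^!\bD(C_2)\subset\bD(C_1)$. If the opposite inclusion holds, then $f_*\bD(C_1)\subset\bD(C_2)$.
\item[(S3)] If moreover $f$ is quasi-smooth, then the image of $f^*$ generates $\bD(\Imm f^\diamondsuit)$. Equivalently, $f_*$ is conservative on this category.
\end{itemize}

If $\fM$ is quasi-compact, then $\IndCoh(\fM)$ is compactly generated with compact objects $\Coh(\fM)$. It has a pairing with $(\mathbb{D}\fF,\gG)=\Hom(\fF,\gG)$ for coherent $\fF$, where $\mathbb{D}$ is Serre duality, and $f_*$ is dual to $f^!$~\cite[Theorem~3.3.5, \S4.4]{DG}. Serre duality preserves singular supports.

\subsection{DT categories}
Let $\uU\subset\nN=\Sing\fM$ be quasi-compact, conical and open. Replace $\fM$ by a quasi-compact open substack containing the image of $\uU$, and set
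\[
\DT(\uU)=\Coh(\fM)/\{\fF:\SSu(\fF)\cap\uU=\emptyset\},\qquad
\tDT(\uU)=\bD(\uU)^{\rm compact}.
\]
Neither depends on the replacement, by~\cite[Lemma~3.2.9]{TodDT} and (S1). The functor $\Gamma_\uU$ is left adjoint to the continuous inclusion $\bD(\uU)\subset\IndCoh(\fM)$. So the objects $\Gamma_\uU\fF$ with $\fF$ coherent are compact generators of $\bD(\uU)$, and we get a functor $\DT(\uU)\to\tDT(\uU)$.

We use the localization theorem~\cite[Theorem~2.1]{Nee} in the following form. Let $\mathbf{C}$ be compactly generated and let $\mathbf{K}$ be the localizing subcategory generated by a thick subcategory $K\subset\mathbf{C}^{\rm compact}$. Then $\mathbf{C}^{\rm compact}/K\to(\mathbf{C}/\mathbf{K})^{\rm compact}$ is fully-faithful and surjective up to direct summands.

\subsection{Koszul duality}\label{subsec:koszul}
Let a torus $T$ act on the data $(Y,V,s)$ of (S1). Put $\widetilde Y=Y\times V^\vee$ and $w(u,\xi)=\xi(s(u))$, so that $\Sing\fU=\mathrm{Crit}(w)$. There is an equivalence $\Phi$ from $\IndCoh([\fU/T])$ to the category of $T\times\C$-equivariant quasi-coherent factorizations of $w$. It matches coherent objects, and turns singular supports into supports (see~\cite[Theorem~3.1, Proposition~3.2]{TodTheta}).

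A coherent $\fF$ is represented by a dg-module over the Koszul algebra $\oO_\fU$ which is locally free of finite rank over $\oO_Y$. Then $\Phi(\fF)=\fF\otimes\oO_{V^\vee}$, and its fiber at $x=(u,\xi)\in\mathrm{Crit}(w)$ is the $\mathbb{Z}/2$-graded complex
\begin{equation}\label{eq:fiber}
(\fF|_u,\ d_\fF+\xi),
\end{equation}
where $\xi$ acts through $V^\vee\subset\oO_\fU$. This complex is acyclic if and only if $x\notin\SSu(\fF)$.

Equivariant maps $Y_1\to Y_2$ and $V_1\to V_2$ compatible with the sections give a morphism $\mathbf{f}\colon\fU_1\to\fU_2$ and a correspondence $\widetilde Y_1\xleftarrow{g}Y_1\times V_2^\vee\xrightarrow{f}\widetilde Y_2$. Under $\Phi$, the functor $\mathbf{f}_*$ becomes $f_*g^*$. If $f$ is proper, $\mathbf{f}^!$ becomes $g_*f^!$ (see~\cite[Subsection~3.3]{TodTheta}).

\section{The stacks of filtered and graded objects}\label{sec:filt}

\subsection{Theta strata}
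Let $\Theta=[\mathbb{A}^1/\Gm]$, $\Filt(\fM)=\mathrm{Map}(\Theta,\fM)$ and $\Grad(\fM)=\mathrm{Map}(B\Gm,\fM)$. We write $p=\ev_1$ and $q=\ev_0$ for the evaluations, $\sigma$ for the section of $q$ given by split filtrations, and $\tau=p\sigma$. A graded point is a pair $(y,\lambda)$ with $\lambda\colon\Gm\to\Aut(y)$. Sheaves on $\Grad(\fM)$ decompose according to their $\lambda$-weights. For quasi-smooth $\fM$ we have the following.
\begin{itemize}
\item[(F1)] (\cite[Section~1]{HLinst}, \cite[Sections~1, 2]{HLder}) Both stacks are quasi-smooth with affine diagonal. The map $p$ is representable and separated. The map $q$ is quasi-smooth, quasi-compact and bijective on connected components. The complexes $\bT_{\Grad(\fM)}$ and $\sigma^*\bT_{\Filt(\fM)}$ are the parts of $\tau^*\bT_\fM$ of weight zero and of weight $\ge0$. In particular $\sigma^*\bT_p$ has negative weights.
\item[(F2)] (\cite[Proposition~5.1, Lemma~5.3, proof of Lemma~5.5]{TodTheta}) There are identifications
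\[
\Grad(\nN)=\Sing\Grad(\fM),\qquad\Filt(\nN)=(p^\diamondsuit)^{-1}(\Imm q^\diamondsuit),
\]
under which the evaluations for $\nN$ are $\ev_1=p^\spadesuit$ and $\ev_0=q^\spadesuit(q^\diamondsuit)^{-1}p^\diamondsuit$.
\end{itemize}

A \emph{$\Theta$-stratum} in a stack $\xX$ is an open and closed substack $\sS\subset\Filt(\xX)$ on which $\ev_1$ is a closed immersion. Its center is $\zZ=\sigma^{-1}\sS$, and $\sS=\ev_0^{-1}\zZ$. In characteristic zero it suffices that $\ev_1$ be finite and radicial on $\sS$~\cite[Section~2.1]{HLinst}. We write $\xX'\prec\xX$ if $\xX'$ is obtained from $\xX$ by successively removing finitely many $\Theta$-strata.

If $\xX\subset\nN$ is open, then $\Filt(\xX)=\ev_0^{-1}\Grad(\xX)$ is open in $\Filt(\nN)$. If $\xX$ is also conical, then so are its $\Theta$-strata and their centers, because $\C$ is connected.

For the rest of this section $\fM$ is quasi-compact, $\fZ\subset\Grad(\fM)$ is a quasi-compact open substack, and $\fS=q^{-1}\fZ$. For $\Lambda\subset\Sing\fZ$ we set $\Lambda^+=q^\diamondsuit(q^\spadesuit)^{-1}\Lambda\subset\Sing\fS$.

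\subsection{Torus charts}
Let $y\in\fM(\mathbb{C})$ and let $T\subset\Aut(y)$ be a torus. A \emph{chart} is a smooth affine morphism
\[
\alpha\colon[\fU/T]\to\fM,
\]
with $\fU$ as in Subsection~\ref{subsec:koszul}, together with a fixed point $u$ over $y$ which induces the inclusion of $T$ and satisfies $ds|_u=0$. Thus $V=\hH^1(\bT_\fM|_y)$.

Charts exist. For classical stacks, a smooth affine morphism from the quotient of an affine scheme by $T$ is given by the main theorem of~\cite{AHR20}. It lifts to $\fM$ because its source has no higher quasi-coherent cohomology (cf.~\cite[Theorem~1.13]{AHHR}). One then takes a minimal homogeneous presentation near $u$. We may shrink $Y$ by inverting invariant functions which do not vanish at $u$.

A cocharacter $\lambda$ of $T$ with $(y,\lambda)\in\fZ$ gives a diagram
\[
\fZ_\alpha=[\fU^{\lambda=0}/T]\xleftarrow{\ q_\alpha\ }\fS_\alpha=[\fU^{\lambda\ge0}/T]\xrightarrow{\ p_\alpha\ }[\fU/T],
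\]
where $\fU^{\lambda\ge0}$ is the derived zero locus of $Y^{\lambda\ge0}\to V^{\lambda\ge0}$, and similarly for $\fU^{\lambda=0}$. After shrinking $Y$, we have smooth maps $\alpha_0\colon\fZ_\alpha\to\fZ$ and $\alpha_+\colon\fS_\alpha\to\fS$, and $\alpha_0$ is a chart at $(y,\lambda)$. Finitely many such maps $\alpha_0$ cover $\fZ$.

\begin{lem}\label{lem:chart}
The map $b\colon\fS_\alpha\to\fS\times_\fZ\fZ_\alpha$ is surjective. For $\gG$ in $\IndCoh(\fS)$ or $\QCoh(\fS)$, consider the natural map
\[
A=\alpha_0^*q_*\gG\longrightarrow B=q_{\alpha*}\alpha_+^*\gG .
\]
Its cone is a finite extension of shifts of objects $B\otimes K$, where the $K$ are vector bundles of negative weight on $\fZ_\alpha$. Moreover, $A=0$ implies $B=0$.
\end{lem}

\begin{proof}
An $R$-point of $\fS\times_\fZ\fZ_\alpha$ is a map $\Theta_R\to\fM$ together with a lift along $\alpha$ over $B\Gm\times\mathrm{Spec}\,R$. The pull-back of $\alpha$ to $\Theta_R$ is given by a smooth graded $R[z]$-algebra, where $z$ has weight $-1$. The fiber of $b$ is the space of graded homomorphisms from this algebra to $R[z]$ which extend the given one modulo $z$.

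In graded algebras we have $R[z]=\lim R[z]/z^{i+1}$. The lifts from $R[z]/z^i$ to $R[z]/z^{i+1}$ form a torsor under the weight $i$ part of $\bT_\alpha|_{\fZ_\alpha}$. Therefore $b$ is a finite composition of torsors under vector bundles of positive weight pulled back from $\fZ_\alpha$.

For a torsor $b'$ under a vector bundle $N$, the relative de Rham complex is a finite resolution
\[
0\to\oO\to b'_*\oO\to b'_*\oO\otimes N^\vee\to\cdots\to b'_*\oO\otimes\det N^\vee\to0,
\]
and $b'_*\oO$ has an exhaustive increasing filtration with graded pieces $\Sym^iN^\vee$. By induction, $\Cone(\oO\to b_*\oO)$ is a finite extension of shifts of sheaves $b_*\oO\otimes K$ as in the statement, and $b_*\oO$ is built by extensions and colimits from vector bundles pulled back from $\fZ_\alpha$. Tensor with the pull-back of $\gG$ and push forward to $\fZ_\alpha$. By smooth base change and the projection formula, $\oO$ gives $A$ and $b_*\oO$ gives $B$.
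\end{proof}

\begin{lem}\label{lem:q}
\begin{enumerate}
\item The functor $q_*$ is conservative on $\bD((\Sing\fZ)^+)$.
\item For conical locally closed $\Lambda\subset\Sing\fZ$, we have $q_*\Gamma_{\Lambda^+}\cong\Gamma_\Lambda q_*$ and $q^*\bD(\Lambda)\subset\bD(\Lambda^+)$.
\item The cone of $\oO_\fZ\to q_*\oO_\fS$ has negative weights. So does $q_*K$, if $K$ is perfect and $\sigma^*K$ has negative weights.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $q_*\gG=0$, then $B=0$ in every chart, so $\alpha_+^*\gG=0$ by (S3). The maps $\alpha_+$ cover $\fS$.

(2) Let $C\subset\Sing\fZ$ be conical and closed. The functors $q^*$ and $q^!$ differ by a shifted line bundle, so (S2) gives $q^*\bD(C)\subset\bD(C^+)$. By adjunction, $q_*\bD(C^+)^\perp\subset\bD(C)^\perp$. By (S2) for $q_\alpha$ and Lemma~\ref{lem:chart}, we also have $q_*\bD(C^+)\subset\bD(C)$. Hence $q_*\Gamma_{C^+}\cong\Gamma_Cq_*$. If $\Gamma_C\eE=0$, then
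\[
q_*\Gamma_{C^+}q^*\eE\cong\Gamma_C(q_*\oO\otimes\eE)=0,
\]
so $\Gamma_{C^+}q^*\eE=0$ by (1). Both claims follow by writing $\Lambda=C\setminus C'$.

(3) The algebra of functions on $\fU^{\lambda\ge0}$ has weights $\le0$, and its weight zero part is the algebra of functions on $\fU^{\lambda=0}$. Filtering by its negative part proves the claims for $q_\alpha$. They pass to $q$ by Lemma~\ref{lem:chart}.
\end{proof}

\subsection{Adjoint functors and their weights}
For $\fF\in\IndCoh(\fM)$, let $R_j\fF$ be the weight $j$ part of $q_*p^!\fF$. The next proposition extends the computations of~\cite[Proposition~6.7, Lemma~6.8]{TodTheta}.

\begin{prop}\label{prop:finite}
Let $\fF\in\Coh(\fM)$.
\begin{enumerate}
\item The object $R_j\fF$ is coherent, and is zero for $j\gg0$.
\item There are objects $L_j\fF\in\Coh(\fZ)_j$, zero for $j\ll0$, such that
\[
\Hom(L_j\fF,\eE)\cong\Hom(\fF,p_*q^*\eE)
\]
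functorially in $\eE\in\IndCoh(\fZ)_j$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Take a chart, and write $P=\Phi(\alpha^*\fF)$ and $\bT=\bT_\fM|_y$. Up to shift,
\[
\alpha_+^*p^!\fF\cong p_\alpha^!\alpha^*\fF\otimes\det\bT_\alpha^\vee\otimes\det\bT_{\alpha_+}.
\]
By Subsection~\ref{subsec:koszul} and flat base change, $q_{\alpha*}p_\alpha^!$ corresponds to the following operation, up to shift. Restrict to $\widetilde Y^{\lambda\ge0}$, twist by the determinant of the normal bundle of $Y^{\lambda\ge0}\subset Y$, and push forward along $\rho\colon\widetilde Y^{\lambda\ge0}\to\widetilde Y^{\lambda=0}$.

After shrinking $Y$, all these line bundles are characters of $T$. Let $\kappa$ be their product. Since $\bT=T_uY-V-\mathrm{Lie}(T)-\bT_\alpha|_u$ as virtual representations, the object $B=q_{\alpha*}\alpha_+^*p^!\fF$ satisfies, up to shift,
\begin{equation}\label{eq:B}
\Phi(B)\cong\rho_*(P|_{\widetilde Y^{\lambda\ge0}})\otimes\kappa,\qquad
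\langle\lambda,\kappa\rangle=\langle\lambda,(\bT+V)^{\lambda<0}\rangle .
\end{equation}
Filter the right hand side by the powers of the ideal $I$ of $\widetilde Y^{\lambda=0}$ in $\widetilde Y^{\lambda\ge0}$. The graded pieces are
\begin{equation}\label{eq:gr}
P|_{\widetilde Y^{\lambda=0}}\otimes\Sym^i(I/I^2)\otimes\kappa,\qquad i\ge0.
\end{equation}
The bundle $I/I^2$ has negative weights, so this filtration is finite in each weight. Thus $B$ has coherent weight parts which vanish in large weights. By Lemma~\ref{lem:chart}, the same holds for $\alpha_0^*q_*p^!\fF$.

(2) We may assume that $\fZ$ is connected. By~\cite[Lemma~5.2]{TodTheta}, we have $q^!=q^*(-\otimes\omega)$ for a shifted line bundle $\omega$ on $\fZ$. By (F1), its weight is $e=-\langle\lambda,\bT^{\lambda>0}\rangle$. Then
\[
\Hom(\fF,p_*q^*\eE)=(\mathbb{D}\fF,p_*q^!(\eE\otimes\omega^{-1}))=(R_{e-j}\mathbb{D}\fF,\eE\otimes\omega^{-1}).
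\]
So by (1) we can take
\begin{equation}\label{eq:L}
L_j\fF=\omega\otimes\mathbb{D}R_{e-j}\mathbb{D}\fF.\qedhere
\end{equation}
\end{proof}

Let $\fF\in\Coh(\fM)$, and let $(x,\lambda)$ be a graded point of $\nN$ over $(y,\lambda)\in\fZ$. With $\bT=\bT_\fM|_y$, we define
\begin{align*}
r_\fF(x,\lambda)&=\max\{j:(x,\lambda)\in\SSu(R_j\fF)\},\\
l_\fF(x,\lambda)&=\min\{j:(x,\lambda)\in\SSu(L_j\fF)\},\\
a_\fF(x,\lambda)&=r_\fF(x,\lambda)-\langle\lambda,\bT^{\lambda<0}\rangle,
\end{align*}
where $\max\emptyset=-\infty$ and $\min\emptyset=\infty$. These numbers do not depend on $\fZ$. The following description is needed only in Section~\ref{sec:wall}.

\begin{prop}\label{prop:weights}
Let $T\subset\Aut(x)$ be a torus and let $V=\hH^1(\bT)$.
\begin{enumerate}
\item There is a finite set $\Pi$ of characters of $T$, empty exactly when $x\notin\SSu(\fF)$, such that for every cocharacter $\lambda$ of $T$,
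\[
a_\fF(x,\lambda)=\max_{\chi\in\Pi}\langle\lambda,\chi\rangle+\langle\lambda,V^{\lambda<0}\rangle .
\]
We use this formula to extend $a_\fF(x,-)$ to real cocharacters.
\item We have $l_\fF(x,\lambda)=-a_\fF(x,-\lambda)$.
\item Let $x\in\SSu(\fF)$, $x'=(x,\lambda)$ and $\fF'=R_j\fF$ with $j=r_\fF(x,\lambda)$. Then $\mu\mapsto a_{\fF'}(x',\mu)$ differs by a linear function from the one-sided derivative of $a_\fF(x,-)$ at $\lambda$ in the direction $\mu$.
\end{enumerate}
\end{prop}

\begin{proof}
Take a chart for $(y,T)$. The point $x$ lifts to a $T$-fixed point $(u,\xi)$. Let $\Pi$ be the set of weights of the cohomology of the fiber of $P=\Phi(\alpha^*\fF)$ there, and put $h(\lambda)=\max_{\chi\in\Pi}\langle\lambda,\chi\rangle$.

Near $(u,\xi)$, the summands of $P|_{\widetilde Y^{\lambda=0}}$ of weight $>h(\lambda)$ vanish. If $\Pi\ne\emptyset$, the summand $P'$ of weight $h(\lambda)$ does not. By \eqref{eq:gr} and Lemma~\ref{lem:chart}, near this point $\Phi(\alpha_0^*R_j\fF)$ vanishes for $j>h(\lambda)+\langle\lambda,\kappa\rangle$, and is a shift of $P'\otimes\kappa$ for $j=h(\lambda)+\langle\lambda,\kappa\rangle$. Together with \eqref{eq:B}, this proves (1).

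It also shows that the set of weights attached to $\fF'$ in the chart $\alpha_0$ is a translate of $\{\chi\in\Pi:\langle\lambda,\chi\rangle=h(\lambda)\}$. The obstruction space of that chart is $V^{\lambda=0}$. So (3) follows by differentiating the formula in (1).

Up to shift, $\alpha^*\mathbb{D}\fF=\hH om_{\oO_Y}(\alpha^*\fF,\omega_Y)\otimes\det\bT_\alpha$. By \eqref{eq:fiber}, the set of weights attached to $\mathbb{D}\fF$ is $-\Pi-\det(\bT+V)$. Hence
\[
r_{\mathbb{D}\fF}(x,\lambda)=h(-\lambda)-\langle\lambda,(\bT+V)^{\lambda>0}\rangle .
\]
By \eqref{eq:L}, we get $l_\fF(x,\lambda)=e-r_{\mathbb{D}\fF}(x,\lambda)=-h(-\lambda)+\langle\lambda,V^{\lambda>0}\rangle$, which is (2).
\end{proof}

\begin{rmk}\label{rmk:diag}
It is enough that the diagonal of $t_0(\fM)$ be affine relative to a quasi-separated algebraic space $M$. Indeed $\Filt$ and $\Grad$ commute with \'etale base change on $M$. So (F1) holds with relatively affine diagonals, and one can take charts over affine schemes \'etale over $M$. By~\cite{AHR}, this condition holds for a stack with affine stabilizers, separated diagonal and a good moduli space $M$.
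\end{rmk}

\section{Kashiwara's lemma for singular supports}

The following proposition takes the place of the properness of $p$.

\begin{prop}\label{prop:K}
Let $f\colon\fA\to\fB$ be a representable separated morphism of quasi-compact quasi-smooth stacks. Let $\Lambda\subset\Sing\fA$ be conical and locally closed, and give $\widetilde\Lambda=(f^\diamondsuit)^{-1}\Lambda$ its reduced structure. Suppose that $f^\spadesuit$ restricts to an immersion on $\widetilde\Lambda$, with image $\sS$.
\begin{enumerate}
\item For $\fF\in\IndCoh(\fB)$, we have $\Gamma_\Lambda f^!\fF=0$ if and only if $\Gamma_\sS\fF=0$.
\item The functor $f_*$ maps $\bD(\Lambda)$ to $\bD(\sS)$, and $\Gamma_\Lambda f^!\colon\bD(\sS)\to\bD(\Lambda)$ is its right adjoint.
\item For $\gG\in\bD(\Lambda)$, the object $\Gamma_\Lambda f^!f_*\gG$ has an exhaustive increasing filtration with graded pieces $\Sym^i(\bT_f)\otimes\gG$, $i\ge0$. The unit is the inclusion of the piece with $i=0$.
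\end{enumerate}
\end{prop}

\begin{proof}
We use ind-coherent sheaves on inf-schemes, with their base change and projection formulas~\cite[Chapter~3]{GR}. They extend from schemes to quasi-compact separated algebraic spaces by \'etale descent.

\emph{Step 1: the candidate for the unit.} Factor $f$ as
\[
\fA\xrightarrow{\ \pi\ }\widehat\fB=\fA_\dR\times_{\fB_\dR}\fB\xrightarrow{\ \widehat f\ }\fB .
\]
The map $\pi$ is a nil-isomorphism with relative tangent complex $\bT_f$. Hence $\pi^!$ is conservative with left adjoint $\pi_*$, and the monad $\pi^!\pi_*$ has a filtration, starting with its unit, with graded pieces $\Sym^i(\bT_f)\otimes-$~\cite[Chapter~9, Theorem~6.1.2]{GR}. In particular $\pi^!\pi_*$ preserves $\bD(\Lambda)$.

Since $f$ is separated, the diagonal $\Delta$ of $\widehat f$ is the formal completion along a closed subset. Base change and the counit of $(\Delta_*,\Delta^!)$ give a map
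\begin{equation}\label{eq:theta}
\mathrm{id}=\mathrm{pr}_{1*}\Delta_*\Delta^!\mathrm{pr}_2^!\longrightarrow\mathrm{pr}_{1*}\mathrm{pr}_2^!=\widehat f^!\widehat f_* .
\end{equation}
For $\gG\in\bD(\Lambda)$ we obtain maps
\begin{equation}\label{eq:unit}
\gG\to\pi^!\pi_*\gG\to\Gamma_\Lambda f^!f_*\gG .
\end{equation}
We must prove (1), that $f_*\gG\in\bD(\sS)$, that the second map in \eqref{eq:unit} is invertible, and that the composition is the unit of an adjunction. All the functors commute with smooth base change on $\fB$, and mapping spaces satisfy smooth descent. So we may assume that $\fB$ is the derived zero locus of $s\colon Y\to V$. Then $A=t_0(\fA)$ is an algebraic space.

\emph{Step 2: reduction to D-modules.} Let $\mathsf{D}(A)=\QCoh(A_\dR)$, and let
\[
\mathsf{D}'(A)=\QCoh((A\times V^\vee)_\dR/\C)=\mathsf{D}(A)\otimes\mathsf{D}'(\mathrm{pt})
\]
be the category of weakly equivariant D-modules on $A\times V^\vee$. By (S1), $\mathsf{D}'(Y)$ acts on $\IndCoh(\fB)$ through the underlying $\oO$-modules. By~\cite[Section~3.1]{AG18}, pull-back and tensor product give the first of the equivalences
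\begin{equation}\label{eq:tensor}
\IndCoh(\widehat\fB)\simeq\mathsf{D}(A)\otimes_{\mathsf{D}(Y)}\IndCoh(\fB)\simeq\mathsf{D}'(A)\otimes_{\mathsf{D}'(Y)}\IndCoh(\fB).
\end{equation}
By base change and the projection formula, $\widehat f^!$, $\widehat f_*$ and \eqref{eq:theta} are induced by the corresponding D-module operations for $\phi\colon A\times V^\vee\to Y\times V^\vee$.

For a conical locally closed subset $\iota\colon W\hookrightarrow A\times V^\vee$, the functor $\Gamma_W=\iota_*\iota^!$ on $\mathsf{D}'(A)$ is $\mathsf{D}'(Y)$-linear, so it acts on $\IndCoh(\widehat\fB)$. For subsets of $Y\times V^\vee$, the same construction gives the functors of (S1) on $\IndCoh(\fB)$.

By Kashiwara's lemma, the image of $\Gamma_W$ in $\mathsf{D}'(A)$ is the category of weakly equivariant D-modules on $W$. Since $\phi$ maps $\widetilde\Lambda$ isomorphically to $\sS$, the functors $\phi_*$ and $\Gamma_{\widetilde\Lambda}\phi^!$ are inverse equivalences between $\Imm\Gamma_{\widetilde\Lambda}$ and $\Imm\Gamma_\sS$. The isomorphism $\mathrm{id}\to\Gamma_{\widetilde\Lambda}\phi^!\phi_*$ is given by the diagonal, since $\widetilde\Lambda\times_{Y\times V^\vee}\widetilde\Lambda$ lies in the diagonal. These are identities of $\mathsf{D}'(Y)$-linear functors, so they persist in \eqref{eq:tensor}. Thus we have inverse equivalences
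\begin{equation}\label{eq:kash}
\widehat f_*\colon\Gamma_{\widetilde\Lambda}\IndCoh(\widehat\fB)\rightleftarrows\bD(\sS)\colon\Gamma_{\widetilde\Lambda}\widehat f^!
\end{equation}
with unit induced by \eqref{eq:theta}. We also have $\Gamma_{\widetilde\Lambda}\widehat f^!\cong\Gamma_{\widetilde\Lambda}\widehat f^!\Gamma_\sS$, because $\widetilde\Lambda\subset\phi^{-1}\sS$.

\emph{Step 3: compatibility of $\pi^!$ with supports.} Let $C\subset\Sing\fA$ be conical and closed, and let $\widetilde C=(f^\diamondsuit)^{-1}C$. We claim that $\pi^!\Gamma_{\widetilde C}\cong\Gamma_C\pi^!$. It suffices to show that $\pi^!$ sends the image and the kernel of $\Gamma_{\widetilde C}$ into those of $\Gamma_C$.

This is \'etale local on $\fA$, so we may assume that $f$ factors through a closed immersion $i\colon\fA\to\fB\times\mathbb{A}^k$. Then \eqref{eq:tensor} is the full subcategory of $\mathsf{D}(\mathbb{A}^k)\otimes\IndCoh(\fB)$ of objects supported on $A$. We have $\pi^!=i^!\circ o$, where $o$ is the forgetful functor to $\IndCoh(\fB\times\mathbb{A}^k)$, and $o$ commutes with $\Gamma_{\widetilde C}$ by (S1). By (S2), we have $i^!\bD(\widetilde C)\subset\bD(C)$ and $i_*\bD(C)\subset\bD(\widetilde C)$. By adjunction, the latter gives $i^!\bD(\widetilde C)^\perp\subset\bD(C)^\perp$. This proves the claim, and hence $\pi^!\Gamma_{\widetilde\Lambda}\cong\Gamma_\Lambda\pi^!$.

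\emph{Step 4: conclusion.} We now have $\Gamma_\Lambda f^!\cong\pi^!\circ\Gamma_{\widetilde\Lambda}\widehat f^!\circ\Gamma_\sS$. Together with \eqref{eq:kash} and the conservativity of $\pi^!$, this gives (1). For $\gG\in\bD(\Lambda)$ we have $\pi^!\pi_*\gG\in\bD(\Lambda)$, so $\pi_*\gG$ lies in the image of $\Gamma_{\widetilde\Lambda}$ by Step~3 and conservativity. Thus $(\pi_*,\pi^!)$ restricts to an adjunction between $\bD(\Lambda)$ and $\Gamma_{\widetilde\Lambda}\IndCoh(\widehat\fB)$. Composing it with \eqref{eq:kash} gives (2), with unit \eqref{eq:unit} and monad $\pi^!\pi_*$. This also proves (3).
\end{proof}

\section{Semiorthogonal decompositions of DT categories}

\subsection{The case of one stratum}
Let $\uU\subset\nN$ be quasi-compact, conical and open, and let $\sS\subset\uU$ be a $\Theta$-stratum with center $\zZ$. We may assume that $\fM$ is quasi-compact. Choose $\fZ$ as in Section~\ref{sec:filt} with $\zZ\subset\Sing\fZ$.

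\begin{thm}\label{thm:sod}
For each $j\in\mathbb{Z}$, the functor $p_*q^*$ restricts to a fully-faithful functor
\[
\Upsilon_j\colon\tDT(\zZ)_j\to\tDT(\uU)
\]
which has both adjoints. Let $\dD_j$ be its image. For $m\in\mathbb{R}$ there is a semiorthogonal decomposition
\[
\tDT(\uU)=\langle\ldots,\dD_{\lceil m\rceil-2},\dD_{\lceil m\rceil-1},\wW_m,\dD_{\lceil m\rceil},\dD_{\lceil m\rceil+1},\ldots\rangle,
\]
and $\wW_m\to\tDT(\uU\setminus\sS)$ is an equivalence. For $\fF\in\Coh(\fM)$, we have $\Gamma_\uU\fF\in\wW_m$ if and only if
\begin{equation}\label{eq:window}
r_\fF(x,\lambda)<m\le l_\fF(x,\lambda)\qquad\text{for all }(x,\lambda)\in\zZ(\mathbb{C}).
\end{equation}
\end{thm}

\begin{proof}
Since $\sS$ is closed in $\uU$, the inclusion $\bD(\sS)\subset\bD(\uU)$ has right adjoint $\Gamma_\sS$ and quotient $\bD(\uU\setminus\sS)$. By (F2), we have $(p^\diamondsuit)^{-1}(\zZ^+)=\ev_0^{-1}\zZ=\sS$, and $p^\spadesuit$ is an immersion on it. So Proposition~\ref{prop:K} applies to $f=p$ and $\Lambda=\zZ^+$. Together with Lemma~\ref{lem:q}, it gives an adjunction
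\[
\Upsilon=p_*q^*\colon\bD(\zZ)\rightleftarrows\bD(\uU)\colon\Upsilon^R=q_*\Gamma_{\zZ^+}p^!=\Gamma_\zZ q_*p^! .
\]
Here $\Upsilon$ lands in $\bD(\sS)$, and $\Upsilon^R$ is continuous and conservative on $\bD(\sS)$. Therefore $\Upsilon$ preserves compact objects, and the images of the $\Upsilon_j$ generate $\bD(\sS)$.

Let $\eE\in\bD(\zZ)$ have weight $j$. By Proposition~\ref{prop:K}(3) and the projection formula, the cone of the unit $\eE\to\Upsilon^R\Upsilon\eE$ is filtered by
\[
\Cone(\oO\to q_*\oO)\otimes\eE\quad\text{and}\quad q_*(\Sym^i\bT_p)\otimes\eE,\quad i\ge1 .
\]
By (F1) and Lemma~\ref{lem:q}(3), these objects have weights $<j$. Hence $\Upsilon_j$ is fully-faithful and $\Hom(\dD_{j'},\dD_j)=0$ for $j'>j$.

Let $\fF\in\Coh(\fM)$. By Proposition~\ref{prop:K}(1), the weight $j$ part of $\Upsilon^R\Gamma_\uU\fF$ is $\Gamma_\zZ R_j\fF$. For $\eE\in\bD(\zZ)_j$ we also have
\[
\Hom(\Gamma_\uU\fF,\Upsilon\eE)=\Hom(\fF,p_*q^*\eE)=\Hom(\Gamma_\zZ L_j\fF,\eE).
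\]
The objects $\Gamma_\uU\fF$ generate $\tDT(\uU)$ as a thick subcategory. So by Proposition~\ref{prop:finite}, the functor $\Upsilon_j$ has adjoints $\Upsilon_j^R$ and $\Upsilon_j^L$ on compact objects, which kill any given object for $j\gg0$ and $j\ll0$ respectively.

Let $\dD_{\ge m}$ and $\dD_{<m}$ be generated by the $\dD_j$ with $j\ge m$ and $j<m$, and put $\wW_m=\dD_{\ge m}^\perp\cap{}^\perp\dD_{<m}$. The formulas for the adjoints give \eqref{eq:window}.

An object $\gG$ of $\tDT(\uU)$ lies in $\dD_j^\perp$ for all $j$ greater than some $j_0$. Projecting it to the admissible subcategory $\langle\dD_j:m\le j\le j_0\rangle$ gives a triangle $\gG_1\to\gG\to\gG_2$ with $\gG_1\in\dD_{\ge m}$ and $\gG_2\in\dD_{\ge m}^\perp$. In the same way there is a triangle $\gG_3\to\gG_2\to\gG_4$ with $\gG_4\in\dD_{<m}$ and $\gG_3\in{}^\perp\dD_{<m}$. Since $\dD_{<m}\subset\dD_{\ge m}^\perp$, we have $\gG_3\in\wW_m$. This proves the decomposition.

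It follows that $\wW_m$ is equivalent to the quotient of $\tDT(\uU)$ by the subcategory generated by all the $\dD_j$. By the localization theorem, $\wW_m\to\tDT(\uU\setminus\sS)$ is fully-faithful and surjective up to direct summands. The category $\wW_m$ is closed under direct summands in $\tDT(\uU)$, so it is idempotent complete, and the functor is an equivalence.
\end{proof}

Applying the theorem repeatedly inside the window gives the following.

\begin{cor}\label{cor:iter}
Let $\uU'\prec\uU$, with strata $\sS_1,\ldots,\sS_N$ removed in this order, and let $m_i\in\mathbb{R}$. Then
\[
\tDT(\uU)=\langle\dD_{1,<m_1},\ldots,\dD_{N,<m_N},\wW_{m_\bullet},\dD_{N,\ge m_N},\ldots,\dD_{1,\ge m_1}\rangle,
\]
where the outer terms decompose into categories $\dD_{i,j}\simeq\tDT(\zZ_i)_j$ which vanish on $\uU'$, and $\wW_{m_\bullet}\to\tDT(\uU')$ is an equivalence. For coherent $\fF$, the object $\Gamma_\uU\fF$ lies in $\wW_{m_\bullet}$ if and only if \eqref{eq:window} holds for each pair $(\zZ_i,m_i)$.
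\end{cor}

\begin{cor}\label{cor:width}
In Theorem~\ref{thm:sod}, let $\fF\in\Coh(\fM)$ satisfy $\SSu(\fF)\cap\uU\subset\sS$. Then $r_\fF(x,\lambda)\ge l_\fF(x,\lambda)$ for all $(x,\lambda)\in\zZ(\mathbb{C})$ with $x\in\SSu(\fF)$.
\end{cor}

\begin{proof}
Otherwise $r_\fF<m\le l_\fF$ at $(x,\lambda)$ for some $m$. By Proposition~\ref{prop:finite}, these inequalities hold outside a conical closed subset $Z\subset\zZ$ which misses $(x,\lambda)$. Remove $\ev_0^{-1}Z$ from $\uU$. The rest of $\sS$ is a $\Theta$-stratum with center $\zZ\setminus Z$, and it contains $x$. Now $\fF$ lies in the window and vanishes off the stratum, so it vanishes at $x$. This is a contradiction.
\end{proof}

\subsection{Comparison with the Verdier quotients}

\begin{exam}\label{exam:nodes}
Theorem~\ref{thm:sod} fails for $\DT$ in place of $\tDT$. Let $C\subset\mathbb{A}^2$ be the curve $v(v-u^2+1)=0$, whose two components meet at the nodes $c_\pm=(\pm1,0)$, and let $\fM=C\times B\Gm$. The complement of the zero section in $\nN$ is $\uU=\uU_+\sqcup\uU_-$, where $\uU_\pm$ lies over $c_\pm$. The substack $\uU_+$ is a $\Theta$-stratum for the tautological cocharacter.

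Suppose that a full subcategory $\wW\subset\DT(\uU)$ maps equivalently to $\DT(\uU_-)$, and let $\fF\in\wW$. A power of $u+1$ kills $\fF$ in $\DT(\uU_-)$, hence also in $\DT(\uU)$. So $\fF$ is perfect at $c_+$, and has the same rank on both components of $C$. But the difference of the two ranks descends to $K_0(\DT(\uU_-))$, and it is non-zero on the structure sheaf of one component.
\end{exam}

\begin{defi}
Let $\uU\subset\xX\subset\nN$ be conical open substacks with $\uU$ quasi-compact. We call $\uU$ \emph{accessible in} $\xX$ if every quasi-compact subset of $\xX$ lies in a quasi-compact conical open $\vV\subset\xX$ with $\uU\prec\vV$. For $\xX=\nN$ we simply call $\uU$ \emph{accessible}. Here $\fM$ need not be quasi-compact.
\end{defi}

\begin{lem}\label{lem:acc}
If $\uU$ is accessible in $\xX'$ and $\xX'\prec\xX$, then $\uU$ is accessible in $\xX$.
\end{lem}

\begin{proof}
We may assume that $\xX'=\xX\setminus\sS$ for one stratum $\sS$ with center $\zZ$. Let $K\subset\xX$ be quasi-compact. Choose a quasi-compact conical open $\zZ'\subset\zZ$ such that $\sS'=\ev_0^{-1}\zZ'$ contains $K\cap\sS$. Since $\ev_0$ is quasi-compact, there is a quasi-compact conical open $\vV'\subset\xX$ with $\vV'\cap\sS=\sS'$. By hypothesis, $(K\cup\vV')\setminus\sS$ lies in a quasi-compact conical open $\vV''\subset\xX'$ with $\uU\prec\vV''$. Put $\vV=\vV'\cup\vV''$. Then $\sS\cap\Filt(\vV)=\sS'$ is a $\Theta$-stratum in $\vV$ with complement $\vV''$.
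\end{proof}

\begin{prop}\label{prop:acc}
Let $\uU$ be accessible. Then $\DT(\uU)\to\tDT(\uU)$ is an equivalence. For any $\Theta$-stratum $\sS\subset\uU$, both $\uU\setminus\sS$ and the center $\zZ\subset\Sing\Grad(\fM)$ are accessible.
\end{prop}

\begin{proof}
Take a quasi-compact open $\fM'\subset\fM$ with $\uU\subset\nN'=\Sing\fM'$, and a quasi-compact conical open $\vV\supset\nN'$ with $\uU\prec\vV$. By Corollary~\ref{cor:iter}, the composition
\[
\tDT(\vV)\to\Coh(\fM')\to\tDT(\uU)
\]
is essentially surjective, and it is the quotient by the categories $\dD_{i,j}$. In particular $\DT(\uU)\to\tDT(\uU)$ is essentially surjective.

Passing to ind-completions, we see that the $\dD_{i,j}$ generate $\bD(\vV\setminus\uU)$. Their restrictions to $\nN'$ are coherent and generate $\IndCoh_{\nN'\setminus\uU}(\fM')$. So $\DT(\uU)\to\tDT(\uU)$ is fully-faithful by the localization theorem.

It is clear that $\uU\setminus\sS$ is accessible. The functor $\Grad$ commutes with $\Filt$ and preserves open immersions and closed immersions, so it preserves the relation $\prec$. Any open and closed substack is a $\Theta$-stratum by means of the constant filtrations. Hence $\zZ\prec\Grad(\uU)\prec\Grad(\vV)$ whenever $\uU\prec\vV$. Every quasi-compact subset of $\Grad(\nN)$ lies in such a $\Grad(\vV)$, so $\zZ$ is accessible by Lemma~\ref{lem:acc}.
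\end{proof}

\begin{cor}\label{cor:main}
If $\uU$ is accessible, then Theorem~\ref{thm:sod} and Corollary~\ref{cor:iter} hold with $\DT$ in place of $\tDT$ throughout. This applies in particular to $\uU=\nN$ when $\fM$ is quasi-compact.
\end{cor}

\section{Categorical wall-crossing for local surfaces}\label{sec:wall}

\subsection{D0-D2-D6 bound states}
We recall the setting from~\cite[Sections~4.1, 4.2]{TodDT}. Let $S$ be a smooth projective surface with an ample divisor $H$. Let $\pi\colon X\to S$ be the canonical bundle and $\overline X$ its projective completion. In the abelian category
\[
\aA_X=\langle\oO_{\overline X},\Coh_{\le1}(X)[-1]\rangle_{\rm ex},
\]
the objects of rank zero are the $G[-1]$, for $G$ a compactly supported sheaf of dimension at most one. We put $\beta_G=\pi_*[G]$, $d_G=H\cdot\beta_G$ and $k_G=\chi(G)$. The slope of $G\ne0$ is $k_G/d_G\in\mathbb{Q}\cup\{\infty\}$.

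Let $\fM$ be the derived stack of pairs $\oO_S\to F$, where $F$ has dimension at most one and class $(\beta,n)$. It is quasi-smooth with affine diagonal, and its tangent complex fits into a triangle
\begin{equation}\label{eq:tangent}
\mathbf{R}\Gamma(F)\to\bT\to\mathbf{R}\Hom(F,F)[1].
\end{equation}
By~\cite[Theorem~4.1.3]{TodDT}, $\nN$ is the stack of objects $E\in\aA_X$ of class $(1,\beta,n)$, trivialized along $\overline X\setminus X$. The sheaf $F$ underlying $E$ is given by an exact functor which sends $G[-1]$ to $\pi_*G$.

Fix $t\in(0,\infty]$. Let $\pP=\pP_n^t(X,\beta)\subset\nN$ consist of the $t$-semistable objects: those whose rank zero subobjects have slope $\le t$ and whose rank zero quotients have slope $\ge t$. It is quasi-compact, conical and open. A non-zero rank zero subobject or quotient of slope $t$ will be called a \emph{wall subobject} or \emph{wall quotient}.

Let $P^-\subset\pP$ consist of the objects with no wall subobject, and $P^+\subset\pP$ of those with no wall quotient. Then $P^\pm=P_n^{t_\pm}(X,\beta)$ for $t<\infty$, while $P^-=P_n(X,\beta)$ and $P^+=I_n(X,\beta)$ for $t=\infty$.

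\subsection{Theta stratifications}
By the Rees construction, a point of $\Filt(\nN)$ is a weighted filtration in $\aA_X$ whose rank one piece has weight zero. Let $\qQ_{d,k}\subset\Filt(\nN)$ be the open and closed substack of two step filtrations given by a subobject $G[-1]$ in weight $1$, with $(d_G,k_G)=(d,k)$. The corresponding part of $\Filt(t_0(\fM))$ is closed in a relative Quot scheme of $F$. So $\qQ_{d,k}\to\nN$ is proper by (F2). The same holds for quotients $G[-1]$ placed in weight $-1$.

Let $\vartheta(G)=\pm(k_G-s\,d_G)$ for a fixed sign and an irrational number $s$. Let $c(E)\ge0$ be the supremum of $\vartheta$ over the rank zero subobjects of $E$.

\begin{lem}\label{lem:strata}
Let $\xX\subset\nN$ be a conical open substack such that $c$ is bounded on its quasi-compact subsets. Then each $E\in\xX$ has a unique subobject $G[-1]$ with $\vartheta(G)=c(E)$. Suppose that $G[-1]\oplus E/G[-1]$ always lies in $\xX$. Then the loci $\xX_{\le c_0}=\{c\le c_0\}$ are conical and open, and $\xX_{\le0}\prec\xX_{\le c_0}$, with strata given by these subobjects. The same holds for quotients.
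\end{lem}

\begin{proof}
Since $0\le d_G\le H\cdot\beta$, the function $\vartheta$ takes finitely many values in each bounded interval, and each value determines $(d_G,k_G)$. So the supremum is attained. If $G$ and $G'$ attain it, then so do $G+G'$ and $G\cap G'$ by additivity. As $\vartheta$ vanishes only on the zero sheaf, we get $G=G'$.

A rank zero subobject of $E_0=G[-1]\oplus E/G[-1]$ is an extension of one of $E/G[-1]$, on which $\vartheta\le0$, by a subobject of $G[-1]$. Hence $c(E_0)=c(E)$.

The locus $\{c>c_0\}$ is a locally finite union of images of the stacks $\qQ_{d,k}$, so it is conical and closed. Let $(d,k)$ correspond to a value $c_0>0$. By the above,
\[
\qQ_{d,k}\cap\Filt(\xX_{\le c_0})=\qQ_{d,k}\times_\nN\xX_{\le c_0}.
\]
This stack is proper and radicial over $\xX_{\le c_0}$, with image $\{c=c_0\}$. Hence it is a $\Theta$-stratum. The case of quotients is dual.
\end{proof}

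A \emph{splitting} is a point $x\in\pP(\mathbb{C})$ with a decomposition $x=E\oplus G[-1]$, where $G\ne0$ has slope $t$. Let $\lambda_G$ be the cocharacter of $\Aut(x)$ which scales $G$. Note that $k_G>0$, because $t>0$.

\begin{lem}\label{lem:PT}
The substack $\pP$ is accessible, and $P^\pm\prec\pP$. The points of the centers for $P^-$ are the $(x,\lambda_G)$, for the splittings in which $E$ has no wall subobject. Those for $P^+$ are the $(x,-\lambda_G)$, for the splittings in which $E$ has no wall quotient.
\end{lem}

\begin{proof}
First let $t<\infty$. Choose irrational $t''<t<t'$ such that $[t'',t']\setminus\{t\}$ contains no fraction with denominator at most $H\cdot\beta$. In a bounded family of sheaves on $S$, the Euler characteristic is bounded above on subsheaves and bounded below on quotients. So the boundedness hypothesis of Lemma~\ref{lem:strata} holds in each of the following cases.
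\begin{enumerate}
\item Take $\xX=\nN$, subobjects, and $\vartheta=k-t'd$. The open part $\nN_1=\xX_{\le0}$ consists of the objects with no rank zero subobject of slope $>t$.
\item Take $\xX=\nN_1$, quotients, and $\vartheta=t''d-k$. All non-zero subsheaves of the maximizing quotient have slope $<t''$, so the associated graded object stays in $\nN_1$. The open part is $\pP$.
\item Take $\xX=\pP$, subobjects, and $\vartheta=k-t''d$. A non-zero maximizer is the largest wall subobject, and the open part is $P^-$.
\item Take $\xX=\pP$, quotients, and $\vartheta=t'd-k$. A non-zero maximizer is the largest wall quotient, and the open part is $P^+$.
\end{enumerate}
In (3) and (4) the associated graded object stays in $\pP$, because its rank zero piece has slope $t$. These two cases give the claims on $P^\pm$. By (2) and Lemma~\ref{lem:acc}, $\pP$ is accessible in $\nN_1$. By (1) and the same lemma, it is accessible in $\nN$.

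Now let $t=\infty$. For $E\in\nN$, the sheaf $\hH^0(E)$ is the ideal of a compactly supported subscheme $Z$ with $\pi_*[Z]\le\beta$. The number $\chi(\oO_Z)$ is bounded below (see~\cite[Subsection~7.2]{TodTheta}), so $\chi(\hH^1(E))$ is bounded above on all of $\nN$. Choose an irrational $t''>0$ larger than this bound, and larger than $k_G$ for all rank zero subobjects of objects of $\pP$. The rank zero quotients of $E$ are given by the quotients of $\hH^1(E)$. So the same argument applies, with (1) omitted, $\nN_1=\nN$, and $\vartheta=k-t''d$ in (4).
\end{proof}

\subsection{Inclusions of window subcategories}
For a splitting, put $b_G=\beta_G\cdot(\beta-\beta_G)$. Sheaves of dimension at most one on $S$ satisfy $\chi(F,F')=-[F]\cdot[F']$. So \eqref{eq:tangent} gives
\begin{equation}\label{eq:wts}
\langle\lambda_G,\bT^{\lambda_G<0}\rangle=-b_G,\qquad\langle\lambda_G,\bT^{\lambda_G>0}\rangle=b_G+k_G .
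\end{equation}
Fix an irrational number $\delta$. We split the strata of Lemma~\ref{lem:PT} into connected components, and use the parameters $m^\pm=-b_G/2\pm\delta k_G$ on the strata for $P^\pm$. Corollary~\ref{cor:main} gives windows $\wW^\pm\subset\DT(\pP)$ with $\wW^\pm\simeq\DT(P^\pm)$.

Let $\fF$ be a coherent complex representing an object of $\DT(\pP)$. For a splitting, define
\[
\psi(x,\pm\lambda_G)=a_\fF(x,\pm\lambda_G)-b_G/2\pm\delta k_G .
\]
This is irrational or $-\infty$, so it is never zero. By \eqref{eq:window}, \eqref{eq:wts} and Proposition~\ref{prop:weights}(2), we have the following descriptions.
\begin{itemize}
\item[(W$^-$)] $\fF\in\wW^-$ if and only if $\psi(x,\lambda_G)<0$ and $\psi(x,-\lambda_G)<0$ for all splittings in which $E$ has no wall subobject.
\item[(W$^+$)] $\fF\in\wW^+$ if and only if $\psi(x,\lambda_G)<0$ and $\psi(x,-\lambda_G)<k_G$ for all splittings in which $E$ has no wall quotient.
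\end{itemize}

\begin{prop}\label{prop:magic}
If $\fF\in\wW^-$, then $\psi(x,\pm\lambda_G)<0$ for all splittings.
\end{prop}

\begin{proof}
The points $(x,\pm\lambda_G)$ form a quasi-compact open and closed substack of $\Grad(\pP)$. On it, $r_\fF$ is bounded above and $\psi$ is the sum of $r_\fF$ and a locally constant function. Suppose that the claim fails. Then $\psi$ attains a maximum $M>0$, on some connected component $\yY$.

Write the points of $\yY$ as $(E\oplus G_1[-1],\epsilon\lambda_{G_1})$, with a fixed sign $\epsilon$. Let $j$ be the maximum of $r_\fF$ on $\yY$, and put $\fF'=R_j\fF$. The locus in $\yY$ where $\psi=M$ is the non-empty closed subset $K=\SSu(\fF')\cap\yY$.

The stack $\yY$ is a component of the product of a stack of $t$-semistable objects $E$ and a stack of semistable sheaves $G_1$ of slope $t$. Lemma~\ref{lem:PT} for the first factor gives a $\Theta$-stratification of $\yY$ by the largest wall subobject of $E$. By (W$^-$), the set $K$ misses the open part.

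Take the last stratum which meets $K$, and remove the earlier ones from $\yY$. What remains of $K$ lies in this stratum. Being closed, it contains a point of the center. This point has the form $(z,\epsilon\lambda_{G_1})$, where
\[
z=E_0\oplus G_1[-1]\oplus G_2[-1],
\]
the sheaf $G_2\ne0$ has slope $t$, and $E_0$ has no wall subobject. The cocharacter of the stratum is $\lambda_{G_2}$.

Let $\beta_0,\beta_1,\beta_2$ be the curve classes of the three summands, and let $T=\Gm^2$ scale $G_1$ and $G_2$. Put $\lambda=\epsilon\lambda_{G_1}$, $\mu=\epsilon\lambda_{G_2}$ and $a=a_\fF(z,-)$. Write $\partial_{\pm\mu}a$ for the one-sided derivatives of $a$ at $\lambda$.

The tangent complex of $\Grad(\fM)$ at our point is $\bT^{\lambda=0}$. By \eqref{eq:tangent}, its part of negative $\lambda_{G_2}$-weight has weight $-1$ and rank $\beta_0\cdot\beta_2$. So Corollary~\ref{cor:width} for $\fF'$, together with Proposition~\ref{prop:weights}(2) and (3), gives
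\begin{equation}\label{eq:width}
\partial_\mu a+\partial_{-\mu}a\ge\beta_0\cdot\beta_2 .
\end{equation}

Let $e_1,e_2$ be the standard characters of $T$. By \eqref{eq:tangent}, the weights of $V=\hH^1(\bT)$ are among $0,\pm e_1,\pm e_2,\pm(e_1-e_2)$. None of them changes sign on the cone spanned by $\lambda$ and $\lambda+\mu$, or on the cone spanned by $\lambda$ and $-\mu$. By Proposition~\ref{prop:weights}(1), the function $a$ is convex and positively homogeneous on each of these cones. Therefore
\[
a(\lambda+\mu)\ge a(\lambda)+\partial_\mu a,\qquad a(-\mu)\ge\partial_{-\mu}a .
\]
Adding these and using \eqref{eq:width}, we get
\[
a(\lambda+\mu)+a(-\mu)\ge a(\lambda)+\beta_0\cdot\beta_2 .
\]
We have $b_{G_1\oplus G_2}+b_{G_2}-b_{G_1}=2\beta_0\cdot\beta_2$, and $k_G$ is additive. So this inequality reads
\[
\psi(z,\lambda+\mu)+\psi(z,-\mu)\ge\psi(z,\lambda)=M .
\]
Now $\lambda+\mu=\epsilon\lambda_{G_1\oplus G_2}$ and $E_0$ has no wall subobject, so $\psi(z,\lambda+\mu)<0$ by (W$^-$). Hence $\psi(z,-\mu)>M$, which contradicts the choice of $M$.
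\end{proof}

\begin{thm}\label{thm:wall}
For all $S,H,\beta,n$ and $t\in(0,\infty]$, we have $\wW^-\subset\wW^+$. Hence there is a fully-faithful functor
\[
\DT(P^-)\simeq\wW^-\subset\wW^+\simeq\DT(P^+).
\]
\end{thm}

\begin{proof}
Since $k_G>0$, the inequalities of Proposition~\ref{prop:magic} imply those of (W$^+$).
\end{proof}

\end{document}
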